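# Kitaoka's conjecture for all integer-valued ternary lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many totally real number fields admit a universal ternary quadratic lattice, and that all of them have degree less than 5000. The lattice need not be classical or free. Finiteness was previously known for classical forms, and for general lattices over fields of fixed degree. The proof is unconditional. It combines escalation with a bound for the error term of a theta series that is uniform in the field.

## 1. Introduction

Let $K$ be a totally real number field of degree $d$ and discriminant $\Delta$. Let $\mathcal O$ be its ring of integers and $\mathcal O^+$ the set of totally positive elements of $\mathcal O$.

A *lattice* is a finitely generated $\mathcal O$-module $L$ spanning a totally positive definite quadratic space $(KL,Q)$. We write $B$ for the symmetric bilinear form with $B(v,v)=Q(v)$. The lattice is *integer-valued* if $Q(L)\subseteq\mathcal O$, *classical* if $B(L,L)\subseteq\mathcal O$, and *universal* if $Q(L)=\mathcal O^+\cup\{0\}$. It is *ternary* if it has rank 3. Quadratic forms correspond to free lattices.

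In the early 1990s Kitaoka conjectured that only finitely many $K$ admit a universal classical ternary form. The general version of the conjecture, stated for example in [KKPYZ], asserts the same for all ternary lattices.

### Previous results

- Chan, Kim and Raghavan [CKR] showed that the real quadratic fields with a universal classical ternary form are $\mathbb Q(\sqrt2)$, $\mathbb Q(\sqrt3)$ and $\mathbb Q(\sqrt5)$.
- Kala, Kominers, Oller and Yatsyna [KKOY] proved in November 2026 that these are the only such fields in any degree. This settled the classical case. They state that the non-classical case remains open. Their treatment of non-free classical lattices assumes that $K$ has a non-square totally positive unit.
- For general lattices, the degree must be even (Earnest and Khosravani [EK]).
- Only finitely many quadratic fields occur (Kim, Kim and Park [KKP]). In fact at most 13 occur, and conjecturally exactly 13 (Kala, Krásenský, Park, Yatsyna and Żmija [KKPYZ]).
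- Only finitely many fields of each *fixed* degree occur (Kala and Yatsyna [KY]).

The non-classical problem has more solutions than the classical one. For example, Krásenský and Scharlau have announced universal ternary forms over two quartic fields (see [KKOY, §1]). The classical arguments start by splitting off a vector of norm 1 as an orthogonal summand, which is not possible in general. To my knowledge, no bound on the degree was known.

### New results

**Theorem 1.** *Only finitely many totally real number fields admit a universal ternary lattice. All of them have degree less than $5000$. Up to isometry, there are only finitely many universal ternary lattices over all totally real fields together.*

The degree bound is the new ingredient. We prove it in the following form.

**Theorem 2.** *If $d\ge5000$, then every integer-valued ternary lattice over $K$ fails to represent some $\alpha\in\mathcal O^+$ with $N(\alpha)\le\Delta^2$.*

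We do not determine the finite list of fields, and the constant 5000 is not optimized.

### Method

We use escalation, which DeBenedetto and Rouse [DR], following Bhargava and Hanke [BH], use to prove universality theorems over $\mathbb Z$. Escalation forces a known sublattice. A theta series is then split into a main term and an error term, and the error is bounded through the dual form without being computed (compare [DR, §6]). Here the aim is to *disprove* universality.

Put $\delta=\Delta^{1/d}$. At scale $T$, the main term of the theta series of an integer-valued ternary lattice is at most $(2(T/\delta)^{3/2})^d$. The main term of the corresponding sum over $\mathcal O^+$ is $(T/(\pi\sqrt\delta))^d$. The second is larger when
$$T<\frac{\delta^2}{4\pi^2},\qquad 4\pi^2=39.47\ldots$$
It therefore suffices to control both error terms at $T=\delta^2/40$.

The first escalation step reduces this task to lattices of rank one and two. For these we bound the error on average over the unit torus. In place of the Petersson norm estimate of [DR], we adapt Zimmert's contour method [Z] for ideals of small norm and regulators. The use of a quotient of gamma factors together with positivity in Section 3 is his idea.

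## 2. Lattices and theta series

Write $\alpha_1,\dots,\alpha_d$ for the conjugates of $\alpha\in K$. Let $\mathfrak d$ be the different and $U$ the unit group.

### Volumes and duals

Let $M$ be a lattice of rank $r$, not necessarily integer-valued. Its volume $\mathfrak vM$ is the fractional ideal generated by the Gram determinants $\det(B(v_i,v_j))$ of $r$-tuples in $M$. Put
$$D(M)=N(\mathfrak vM)^{1/d},\qquad \nu(v)=N(Q(v))^{1/d},$$
$$M^\#=\{w\in KM: B(w,M)\subseteq\mathcal O\},\qquad M^*=\mathfrak d^{-1}M^\#.$$

A sublattice $M_1$ is *saturated* if $M_1=M\cap KM_1$. In that case we identify $M/M_1$ with the orthogonal projection of $M$ to $(KM_1)^\perp$. By localizing at each prime one checks that
$$D(M)=D(M_1)D(M/M_1),\qquad D(M^\#)=D(M)^{-1},$$
and that $D(M')\ge D(M)$ for every sublattice $M'\subseteq M$ of full rank.

If $J\subseteq M^\#$ is saturated, then the projection of $M$ to $KJ$ has dual $KJ\cap M^\#=J$. Hence
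$$M/(M\cap J^\perp)=J^\#. \tag{1}$$

Let $\mu(M)$ be the infimum of $D(J)$ over all rank one sublattices $J\subseteq M^\#$. If $M$ has rank one, then $\mu(M)=1/D(M)$. For $0\ne w\in M^*$, the lattice $\mathfrak dw\subseteq M^\#$ has $D(\mathfrak dw)=\delta^2\nu(w)$. Therefore
$$\nu(w)\ge\mu(M)/\delta^2\qquad(0\ne w\in M^*). \tag{2}$$

### Theta series

For $y\in\mathbb R_{>0}^d$ put $N(y)=\prod_j y_j$ and
$$\theta_M(y)=\sum_{v\in M}\exp\Big(-\pi\sum_j y_jQ(v)_j\Big).$$
With respect to $\operatorname{Tr}B$, the $\mathbb Z$-lattice $M$ has dual $M^*$ and covolume $V=(\delta^rD(M))^{d/2}$. Poisson summation gives
$$\theta_M(y)=V^{-1}N(y)^{-r/2}\,\theta_{M^*}(y^{-1}). \tag{3}$$

A Gaussian has positive Fourier transform. By Poisson summation, its sum over a translate of a lattice is therefore at most its sum over the lattice. Applying this to each coset of a saturated sublattice $M_1$ gives the standard inequality
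$$\theta_M(y)\le\theta_{M_1}(y)\,\theta_{M/M_1}(y). \tag{4}$$

### Averaging over the unit torus

By Dirichlet's unit theorem, the group
$$\mathbb T=\{u\in\mathbb R_{>0}^d:N(u)=1\}/U^2$$
is compact. Give it Haar measure of mass 1. Since $\theta_M$ is invariant under $U^2$, we may define
$$\Theta_M(t)=\int_{\mathbb T}\theta_M(tu)\,\mathrm du\qquad(t>0).$$
For a nonzero integer $n$, the map $u\mapsto u^n$ is a surjective endomorphism of $\mathbb T$, so it preserves Haar measure. Thus
$$\int_{\mathbb T}\theta_M(yu^n)\,\mathrm du=\Theta_M\big(N(y)^{1/d}\big). \tag{5}$$

Put $k=r/2$. For $\operatorname{Re}s>k$, Hecke's unfolding of the sum over units gives
$$\Lambda_M(s):=d\int_0^\infty(\Theta_M(t)-1)\,t^{ds}\,\frac{\mathrm dt}t=\pi^{-ds}\Gamma(s)^dZ_M(s), \tag{6}$$
where
$$Z_M(s)=\kappa\sum_{v\in(M\setminus0)/U}\nu(v)^{-ds}.$$
The constant $\kappa>0$ depends only on $K$, and its value will not matter. The integral and the series converge absolutely, because $\Theta_M(t)-1$ decays exponentially at infinity and is $O(t^{-dk})$ at zero.

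Split the integral at $t=1$ and use (3). This gives
$$\Lambda_M(s)=-\frac1s+\frac1{V(s-k)}+d\int_1^\infty\Big[(\Theta_M(t)-1)t^{ds}+V^{-1}(\Theta_{M^*}(t)-1)t^{d(k-s)}\Big]\frac{\mathrm dt}t.$$
So $\Lambda_M$ is meromorphic, and its only poles are simple poles at $0$ and $k$. It is bounded in vertical strips away from these poles, and
$$\operatorname{Res}_{s=0}\Lambda_M(s)=-1,\qquad\Lambda_M(s)=V^{-1}\Lambda_{M^*}(k-s). \tag{7}$$

## 3. A uniform bound in ranks one and two

Throughout Sections 3–5 we assume $d\ge5000$.

**Proposition 3.** *Let $M$ be a lattice of rank $r\in\{1,2\}$ with $\nu(v)\ge m>0$ for all nonzero $v\in M$. Put*
$$\tau_1=\frac1{44},\qquad\tau_2=\frac{11}{100},\qquad\beta=\frac r2+0.005.$$
*Then for every $t>0$,*
$$\Theta_M(t)-1\le\frac1{100}\Big(\frac{\tau_r}{mt}\Big)^{d\beta}.$$

*Proof.* Let $\psi=\Gamma'/\Gamma$. This function is increasing and concave on $(0,\infty)$. Put $k=r/2$, $g=0.005$ and $h=0.015$, so that $\beta=k+g$. Put
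$$\sigma=\beta+h,\qquad\beta'=\sigma+h=2\sigma-\beta,\qquad X=m\exp(-2\psi(\sigma)-0.037).$$
Define
$$\Phi(s)=\frac{\Lambda_M(s)(\pi X)^{ds}}{\Gamma(2\sigma-s)^d},\qquad R(s)=\frac{k-s}{(\beta-s)(\beta'-s)^2},$$
and, for $c\in\{-1,\sigma\}$,
$$I(c)=\frac1{2\pi i}\int_{\operatorname{Re}s=c}\Phi(s)R(s)\,\mathrm ds.$$

**Step 1: $I(-1)\ge0$.** For $\operatorname{Re}w=1$, equations (6) and (7) give
$$\Phi(-w)=V^{-1}\pi^{-dk}(\pi^2X)^{-dw}Z_{M^*}(k+w)\Big(\frac{\Gamma(k+w)}{\Gamma(2\sigma+w)}\Big)^d. \tag{8}$$
Hence $\Phi(-w)R(-w)$ is an absolutely convergent sum of positive multiples of functions $e^{wx}\Omega(w)$ with $x\in\mathbb R$, where
$$\Omega(w)=\Big(\frac{\Gamma(k+w)}{\Gamma(2\sigma+w)}\Big)^{d-1}\cdot\frac{\Gamma(k+1+w)}{\Gamma(2\sigma+1+w)}\cdot\Big(1+\frac{\beta'}{\beta+w}\Big)\cdot\frac1{(\beta'+w)^2}.$$

For $a'>a>0$, the beta integral gives
$$\frac{\Gamma(a+w)}{\Gamma(a'+w)}=\frac1{\Gamma(a'-a)}\int_0^\infty e^{-wx}e^{-ax}(1-e^{-x})^{a'-a-1}\,\mathrm dx.$$
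So every factor of $\Omega$ is the Laplace transform of a finite positive measure on $[0,\infty)$. The last factor is the transform of $xe^{-\beta'x}$. By convolution, $\Omega$ is the Laplace transform of a continuous function $\varphi\ge0$ on $\mathbb R$ that vanishes for $x\le0$.

We also have $\Omega(w)=O(|w|^{-2})$ on $\operatorname{Re}w=1$. Fourier inversion therefore gives
$$\frac1{2\pi i}\int_{\operatorname{Re}w=1}e^{wx}\Omega(w)\,\mathrm dw=\varphi(x)\ge0\qquad(x\in\mathbb R).$$
Termwise integration proves $I(-1)\ge0$.

**Step 2: moving the contour.** On $\operatorname{Re}s=\sigma$ we have $2\sigma-s=\bar s$. The gamma factors in $\Phi$ then cancel in absolute value, so
$$|\Phi(s)|\le Z_M(\sigma)X^{d\sigma}\qquad(\operatorname{Re}s=\sigma). \tag{9}$$
By (8), $\Phi$ is also bounded on $\operatorname{Re}s=-1$.

In the region $-1\le\operatorname{Re}s\le\sigma$, $|\operatorname{Im}s|\ge1$, Stirling's formula gives $\Phi(s)=O(e^{C|\operatorname{Im}s|})$ for some $C$. By the Phragmén–Lindelöf principle, $\Phi$ is bounded there. Since $R(s)=O(|s|^{-2})$, we may move the contour from $-1$ to $\sigma$.

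The zero of $R$ cancels the pole at $k$, so only the poles at $0$ and $\beta$ contribute. The residue at $\beta$ is
$$S=\frac g{4h^2}\Phi(\beta)=\frac g{4h^2}Z_M(\beta)X^{d\beta}\Big(\frac{\Gamma(\beta)}{\Gamma(\beta')}\Big)^d>0.$$
By (7), the residue at $0$ is $-k/(\beta\beta'^2\Gamma(2\sigma)^d)$. The sum of the two residues is $I(\sigma)-I(-1)$, so Step 1 gives
$$S\le|I(\sigma)|+\frac k{\beta\beta'^2\,\Gamma(2\sigma)^d}. \tag{10}$$

**Step 3: $|I(\sigma)|\le S/2$.** For real $y$ we have
$$|R(\sigma+iy)|\le\frac{g+h}h\cdot\frac1{h^2+y^2}.$$
The hypothesis on $\nu$ gives $Z_M(\sigma)\le m^{-dh}Z_M(\beta)$. So (9) implies
$$|I(\sigma)|\le\frac{g+h}{2h^2}\,Z_M(\beta)X^{d\beta}(X/m)^{dh}.$$
By concavity of $\psi$,
$$\log\frac{\Gamma(\beta')}{\Gamma(\beta)}=\int_{\sigma-h}^{\sigma+h}\psi(x)\,\mathrm dx\le2h\psi(\sigma).$$
Consequently
$$\frac{|I(\sigma)|}S\le\frac{2(g+h)}g\Big(\frac{Xe^{2\psi(\sigma)}}m\Big)^{dh}=8e^{-0.037\,dh}\le8e^{-2.775}<\frac12,$$
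because $\log16<2.773$.

Now (10) gives $S\le2k/(\beta\beta'^2\Gamma(2\sigma)^d)$. Equivalently,
$$\frac\beta2\Lambda_M(\beta)\le\frac{4kh^2}{g\beta'^2}\Big(\frac{\Gamma(\beta')}{\Gamma(2\sigma)}\Big)^d(\pi X)^{-d\beta}. \tag{11}$$
The first factor on the right equals $0.18k/\beta'^2$, which is less than 1.

**Step 4: returning to $\Theta_M$.** The product formula for $\Gamma$ gives
$$|\Gamma(\beta+iy)/\Gamma(\beta)|^2\le(1+y^2/\beta^2)^{-1}.$$
Since $d\ge2$, Mellin inversion in (6) yields
$$\Theta_M(t)-1\le\Lambda_M(\beta)t^{-d\beta}\cdot\frac1{2\pi}\int_{\mathbb R}\frac{\mathrm dy}{1+y^2/\beta^2}=\frac\beta2\Lambda_M(\beta)t^{-d\beta}.$$
By (11), this is at most $(\tau^*/(mt))^{d\beta}$, where
$$\log\tau^*=\frac1\beta\log\frac{\Gamma(\beta')}{\Gamma(2\sigma)}+2\psi(\sigma)+0.037-\log\pi.$$

It remains to estimate this number. We have $\beta'=k+0.035$, $\sigma=k+0.02$ and $\Gamma(2k)=1$. As $\psi'$ is positive and decreasing, Taylor's theorem gives
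$$\log\frac{\Gamma(\beta')}{\Gamma(2\sigma)}\le\log\Gamma(k)+0.035\,\psi(k)+\frac{0.035^2}2\psi'(k)-0.04\,\psi(2k),$$
$$2\psi(\sigma)\le2\psi(k)+0.04\,\psi'(k).$$
With Euler's constant $\gamma=0.577215\ldots$, the values needed are
$$\psi(\tfrac12)=-\gamma-2\log2,\quad\psi(1)=-\gamma,\quad\psi(2)=1-\gamma,\quad\psi'(\tfrac12)=\frac{\pi^2}2,\quad\psi'(1)=\frac{\pi^2}6.$$
They give the following bounds.

| $r$ | $\log(\Gamma(\beta')/\Gamma(2\sigma))$ | $2\psi(\sigma)$ | $\log\tau^*$ | $\log\tau_r$ |
|---|---|---|---|---|
| 1 | $\le0.5298$ | $\le-3.7296$ | $\le-3.788$ | $\ge-3.785$ |
| 2 | $\le-0.0361$ | $\le-1.0886$ | $\le-2.232$ | $\ge-2.208$ |

In both cases $(\tau^*/\tau_r)^{d\beta}\le e^{-0.003\cdot2500}<1/100$. ∎

Apply the proposition to $M=\mathcal O$ with $Q(x)=x^2$ and $m=1$. Together with (3), it gives
$$(44/\delta)^{d/2}\le\Theta_{\mathcal O}(1/44)\le1.01.$$
Thus we recover a weak form of the known discriminant bounds:
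$$\delta>43.9. \tag{12}$$

## 4. A ternary lattice representing 1 has few vectors

From now on put
$$T=\frac{\delta^2}{40},\qquad A=\frac{11}{10}.$$
Call a measurable function $E\ge0$ on $\mathbb T$ *small* if $\int_{\mathbb T}E\le1/100$.

**Lemma 4.**

*(a) If $M$ has rank one, there is a small $E$ such that*
$$\theta_M(u/T)\le\Big(\frac T{\delta\min(D(M),A)}\Big)^{d/2}(1+E(u)).$$

*(b) If $M$ has rank two and $\mu(M)\ge4A$, there is a small $E$ such that*
$$\theta_M(u/T)=\Big(\frac{T^2}{\delta^2D(M)}\Big)^{d/2}(1+E(u)).$$

*Proof.* (a) Put $a=D(M)$ and $T'=Ta/\min(a,A)\ge T$. By monotonicity and (3),
$$\theta_M(u/T)\le\theta_M(u/T')=\Big(\frac{T'}{\delta a}\Big)^{d/2}\theta_{M^*}(T'u^{-1}).$$
By (2), Proposition 3 applies to $M^*$ with $m=1/(a\delta^2)$. We have $mT'\ge1/(40A)=\tau_1$. By (5), the function $E(u)=\theta_{M^*}(T'u^{-1})-1$ is small.

(b) Use (3) and put $E(u)=\theta_{M^*}(Tu^{-1})-1$. By (2), Proposition 3 applies to $M^*$ with $m=4A/\delta^2$. Since $mT=\tau_2$, the function $E$ is small. ∎

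**Proposition 5.** *Let $L$ be an integer-valued ternary lattice that represents $1$. There is a function $E_L\ge0$ with $\int_{\mathbb T}E_L\le3/100$ such that*
$$\theta_L(u/T)\le\big(2(T/\delta)^{3/2}\big)^d\exp(E_L(u)).$$

*Proof.* Choose $v_1\in L$ with $Q(v_1)=1$. The sublattice $\mathcal Ov_1$ is saturated, because $\lambda v_1\in L$ implies $\lambda^2\in\mathcal O$. Put $M=L/\mathcal Ov_1$.

For any three vectors of $L$, write their Gram matrix with diagonal entries $q_i\in\mathcal O$ and off-diagonal entries $c_{ij}/2$, where $c_{ij}\in\mathcal O$. Four times its determinant is
$$4q_1q_2q_3+c_{12}c_{13}c_{23}-q_1c_{23}^2-q_2c_{13}^2-q_3c_{12}^2\in\mathcal O.$$
Hence $D(M)=D(L)\ge1/4$.

The projection of $x\in L$ to $v_1^\perp$ has $Q$-value $Q(x)-B(x,v_1)^2\in\frac14\mathcal O$. Hence every rank one sublattice $M_1\subseteq M$ also has $D(M_1)\ge1/4$.

We claim that there are small functions $E_1,E_2$ with
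$$\theta_M(u/T)\le(2T/\delta)^d(1+E_1(u))(1+E_2(u)). \tag{13}$$
If $\mu(M)\ge4A$, this follows from Lemma 4(b), with $E_2=0$.

Otherwise there is a rank one lattice $J\subseteq M^\#$ with $D(J)<4A$. We may take $J$ saturated, since saturating does not increase $D(J)$. Put $M_1=M\cap J^\perp$, $a=D(M_1)$ and $a'=D(M/M_1)$. By (1) and the bounds above,
$$a\ge\frac14,\qquad a'=\frac1{D(J)}>\frac1{4A},\qquad aa'=D(M)\ge\frac14.$$
The product $\min(a,A)\min(a',A)$ is one of $aa'$, $aA$, $Aa'$ and $A^2$. Each of these is at least $1/4$. So (4) and Lemma 4(a), applied to $M_1$ and $M/M_1$, give (13).

Finally, Lemma 4(a) gives $\theta_{\mathcal Ov_1}(u/T)\le(T/\delta)^{d/2}(1+E_3(u))$ with $E_3$ small. Apply (4) to $\mathcal Ov_1\subset L$ and take $E_L=E_1+E_2+E_3$. ∎

## 5. There are many totally positive integers

Put $b=T/\pi=\delta^2/(40\pi)$ and
$$P(u)=\sum_{\substack{\alpha\in\mathcal O^+\\N(\alpha)\le\Delta^2}}\exp\Big(-\frac1b\sum_ju_j\alpha_j\Big).$$

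**Proposition 6.** *There is a function $E_K\ge0$ with $\int_{\mathbb T}E_K\le2/100$ such that*
$$P(u)\ge\Big(\frac{0.995\,b}{\sqrt\delta}\Big)^d(1-E_K(u)).$$

*Proof.* Let $P_\infty(u)$ be the same sum without the restriction on the norm.

**Step 1: smoothing.** Put $\varepsilon=1/200$. Define $p(x)=0$ for $x\le0$ and
$$p(x)=\frac{e^{-x}-e^{-x/\varepsilon}}{1-\varepsilon}\qquad(x>0).$$
This function is continuous and decays exponentially. Its Fourier transform is
$$\hat p(\xi)=\frac1{(1+2\pi i\xi)(1+2\pi i\varepsilon\xi)}.$$

The function $\prod_j(1+\xi_j^2)^{-1}$ is summable over every lattice in $\mathbb R^d$. So Poisson summation over $\mathcal O$ applies to $\prod_jp(u_jx_j/b)$. Since $(1-\varepsilon)p(x)\le e^{-x}$ for $x>0$, we obtain
$$P_\infty(u)\ge(1-\varepsilon)^d\sum_{\alpha\in\mathcal O}\prod_jp(u_j\alpha_j/b)\ge\Big(\frac{0.995\,b}{\sqrt\delta}\Big)^d(1-E_0(u)), \tag{14}$$
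where
$$E_0(u)=\sum_{0\ne\xi\in\mathfrak d^{-1}}\prod_j|\hat p(b\xi_j/u_j)|.$$

**Step 2: $E_0$ is small.** We write $|\hat p|$ as an average of Gaussians. Let $G,G'$ be independent random variables with density $e^{-x}/\sqrt{\pi x}$ on $(0,\infty)$, and put $W=G+\varepsilon^2G'$. Since $\mathbb E\,e^{-\lambda G}=(1+\lambda)^{-1/2}$, we have
$$|\hat p(\xi)|=\mathbb E\,e^{-4\pi^2W\xi^2}.$$

Let $W_1,\dots,W_d$ be independent copies of $W$. Regard $\mathfrak d^{-1}$ as a rank one lattice with $Q(\xi)=\xi^2$. Proposition 3 applies to it with $m=\delta^{-2}$ and $\beta=0.505$. By Tonelli's theorem and (5) with $n=-2$,
$$\int_{\mathbb T}E_0=\mathbb E\Big[\Theta_{\mathfrak d^{-1}}\big(4\pi b^2(W_1\cdots W_d)^{1/d}\big)-1\Big]\le\frac1{100}\bigg[\Big(\frac{\delta^2}{176\pi b^2}\Big)^\beta\,\mathbb E\,W^{-\beta}\bigg]^d. \tag{15}$$
By (12),
$$\frac{\delta^2}{176\pi b^2}=\frac{100\pi}{11\delta^2}<\frac1{67}.$$

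To estimate the expectation, write $(G,G')=(\rho\sin^2\phi,\rho\cos^2\phi)$. Then $\rho$ has density $e^{-\rho}$, and $\phi$ is independent of $\rho$ and uniform on $(0,\pi/2)$. Since $\sin^2\phi+\varepsilon^2\cos^2\phi\ge\varepsilon^2$,
$$\mathbb E\,W^{-\beta}\le\Gamma(1-\beta)\,\varepsilon^{1-2\beta}\,\frac2\pi\int_0^{\pi/2}\frac{\mathrm d\phi}{\sqrt{\sin^2\phi+\varepsilon^2\cos^2\phi}}.$$
Substitute $x=\cot\phi$ and use the symmetry $x\mapsto1/(\varepsilon x)$. The integral becomes
$$2\int_0^{\varepsilon^{-1/2}}\frac{\mathrm dx}{\sqrt{(1+x^2)(1+\varepsilon^2x^2)}}\le2\operatorname{arsinh}\sqrt{200}<6.7.$$
Also $\Gamma(0.495)<1.8$ and $200^{0.01}<1.06$. Hence
$$\mathbb E\,W^{-\beta}<1.8\cdot1.06\cdot\frac2\pi\cdot6.7<8.14<\sqrt{67}.$$
The last bracket in (15) is therefore less than 1, and $E_0$ is small.

**Step 3: removing large norms.** If $\alpha\in\mathcal O^+$ and $N(\alpha)>\Delta^2$, the AM–GM inequality gives
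$$\frac1b\sum_ju_j\alpha_j>\frac{d\,\delta^2}b=40\pi d.$$
Using this for half of the exponent and then applying Poisson summation, we get
$$P_\infty(u)-P(u)\le e^{-20\pi d}\sum_{\alpha\in\mathcal O}\prod_je^{-|u_j\alpha_j|/(2b)}=e^{-20\pi d}\Big(\frac{4b}{\sqrt\delta}\Big)^d\sum_{\xi\in\mathfrak d^{-1}}\prod_j\frac1{1+(\delta z_j/10)^2},$$
where $z_j=\delta\xi_j/u_j$.

The points $z$ form a lattice in $\mathbb R^d$, and each nonzero one has $\prod_j|z_j|\ge1$. So each cube $n+[0,1)^d$ with $n\in\mathbb Z^d$ contains at most one of them. As $\delta/10>4$, the last sum is at most
$$\Big(2\sum_{n\ge0}\frac1{1+16n^2}\Big)^d<3^d.$$
Therefore
$$P_\infty(u)-P(u)\le\Big(\frac{12e^{-20\pi}b}{\sqrt\delta}\Big)^d<\frac1{100}\Big(\frac{0.995\,b}{\sqrt\delta}\Big)^d.$$
Together with (14), this proves the proposition with $E_K=E_0+1/100$. ∎

### Proof of Theorem 2

Suppose that an integer-valued ternary lattice $L$ represents every $\alpha\in\mathcal O^+$ with $N(\alpha)\le\Delta^2$. Then $L$ represents 1, and $P(u)\le\theta_L(u/T)$ for every $u\in\mathbb T$.

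Since $\int_{\mathbb T}(E_L+E_K)\le0.05$, there is a $u$ with $E_L(u)+E_K(u)\le0.05$. For this $u$, Propositions 5 and 6 give
$$0.95\Big(\frac{0.995\,T}{\pi\sqrt\delta}\Big)^d\le e^{0.05}\big(2(T/\delta)^{3/2}\big)^d.$$
Substituting $T=\delta^2/40$ makes the discriminant cancel:
$$\Big(\frac{0.995\sqrt{40}}{2\pi}\Big)^d\le\frac{e^{0.05}}{0.95}<2.$$
But $0.995\sqrt{40}/(2\pi)>1.0015$. The left side therefore exceeds $1+0.0015\,d\ge8.5$, a contradiction. ∎

## 6. Proof of Theorem 1

By Theorem 2, a field with a universal ternary lattice has degree less than 5000. The finiteness of the set of fields now follows from [KY, Theorem 3], which states that for each $d$ only finitely many totally real fields of degree $d$ admit a universal ternary lattice.

For completeness we give a short proof by escalation, which also shows that there are finitely many lattices. Lemma 7 is a version of the main argument of [KY].

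Regard all fields as subfields of $\mathbb R$. Write $\|\alpha\|=\max_j|\alpha_j|$, and let $K_H$ be the subfield of $K$ generated by all $\alpha\in\mathcal O$ with $\|\alpha\|\le H$. There are only finitely many algebraic integers of degree less than 5000 with $\|\alpha\|\le H$. So for fixed $H$, only finitely many fields $K_H$ arise from fields $K$ of degree less than 5000.

For $v,w$ in an integer-valued lattice we have $2B(v,w)\in\mathcal O$. The Cauchy–Schwarz inequality gives
$$\|2B(v,w)\|\le2\sqrt{\|Q(v)\|\,\|Q(w)\|}. \tag{16}$$

**Lemma 7.** *Let $L$ be universal, and let $v_1,\dots,v_n\in L$ be linearly independent with $\|Q(v_i)\|\le H$, where $H\ge1$. Suppose that $F=K_{12H}$ is not all of $K$, and let $Y$ be the least value of $\|\alpha\|$ on $\mathcal O\setminus F$. Then there is a $v\in L$ outside $\sum_iKv_i$ with $\|Q(v)\|\le3Y$.*

*Proof.* We have $Y>12H$. Choose $\alpha\in\mathcal O\setminus F$ with $\|\alpha\|=Y$, and put $\alpha'=\alpha+\lfloor Y\rfloor+1$. Then $\alpha'\in\mathcal O^+\setminus F$ and $\|\alpha'\|\le3Y$. Choose $v\in L$ with $Q(v)=\alpha'$.

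By (16), all $B(v_i,v_j)$ lie in $F$. Also $\|2B(v,v_i)\|\le\sqrt{12HY}<Y$, so all $B(v,v_i)$ lie in $F$. If $v=\sum_ic_iv_i$, then Cramer's rule gives $c_i\in F$. This would imply $\alpha'=Q(v)\in F$, a contradiction. ∎

Now let $L$ be a universal ternary lattice over a field $K$ of degree less than 5000.

**The first two vectors.** The numbers $x_n=2+2\cos(\pi/2^n)$, for $n\ge1$, are totally positive algebraic integers with $\|x_n\|<4$. They satisfy $x_1=2$ and $x_{n+1}=2+\sqrt{x_n}$, and their degrees are unbounded. So some $x_n$ lies in $K$ and is not a square in $K$. Choose $v_1,v_2\in L$ with $Q(v_1)=1$ and $Q(v_2)=x_n$. These vectors are linearly independent.

**The third vector.** Put $F=K_{48}$ and $\Pi=Fv_1+Fv_2$. By (16), the Gram matrix of $v_1,v_2$ has entries in $F$, and there are only finitely many possibilities for the pair consisting of $F$ and this matrix.

The binary $F$-space $\Pi$ is definite and represents 1, so its form is the norm form of a quadratic extension of $F$. Choose a prime of $F$ that is inert in this extension, and a totally positive integer $\eta\in F$ of odd valuation at that prime. Then $\Pi$ does not represent $\eta$.

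Fix one such $\eta$ for each of the finitely many pairs. Let $H_0\ge144$ be an upper bound for all the numbers $\|\eta\|$. This is an absolute constant.

Choose $w\in L$ with $Q(w)=\eta$. If $w\notin K\Pi$, put $v_3=w$. Otherwise $w\in K\Pi\setminus\Pi$, so by Cramer's rule some $2B(w,v_i)$ lies in $\mathcal O\setminus F$. By (16), this element satisfies $\|2B(w,v_i)\|\le4\sqrt{H_0}$. Lemma 7 with $H=4$ then gives $v_3\in L\setminus K\Pi$ with
$$\|Q(v_3)\|\le12\sqrt{H_0}\le H_0.$$

**Conclusion.** In both cases $L$ contains linearly independent vectors $v_1,v_2,v_3$ with $\|Q(v_i)\|\le H_0$. Since $L$ has rank three, Lemma 7 forces $K=K_{12H_0}$. So there are finitely many possibilities for $K$.

By (16), there are also finitely many possibilities for the Gram matrix of $L_0=\sum_i\mathcal Ov_i$. Finally $L_0\subseteq L\subseteq\frac12L_0^\#$, and $\frac12L_0^\#/L_0$ is finite. So there are finitely many possibilities for $L$ up to isometry. ∎

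## References

[BH] M. Bhargava and J. Hanke, *Universal quadratic forms and the 290-theorem*, preprint.

[CKR] W. K. Chan, M.-H. Kim and S. Raghavan, *Ternary universal integral quadratic forms over real quadratic fields*, Japan. J. Math. 22 (1996), 263–273.

[DR] J. DeBenedetto and J. Rouse, *Quadratic forms representing all integers coprime to 3*, arXiv preprint (2016); Ramanujan J. 46 (2018).

[EK] A. G. Earnest and A. Khosravani, *Universal positive quaternary quadratic lattices over totally real number fields*, Mathematika 44 (1997), 342–347.

[KKOY] V. Kala, S. D. Kominers, M. Oller and P. Yatsyna, *Kitaoka's Conjecture on universal quadratic forms is true*, arXiv:2611.37744.

[KKP] B. M. Kim, M.-H. Kim and D. Park, *Real quadratic fields admitting universal lattices of rank 7*, J. Number Theory 233 (2022), 456–466.

[KKPYZ] V. Kala, J. Krásenský, D. Park, P. Yatsyna and B. Żmija, *Kitaoka's Conjecture for quadratic fields*, arXiv:2501.19371.

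[KY] V. Kala and P. Yatsyna, *On Kitaoka's conjecture and lifting problem for universal quadratic forms*, Bull. Lond. Math. Soc. 55 (2023); arXiv:2110.06260.

[Z] R. Zimmert, *Ideale kleiner Norm in Idealklassen und eine Regulatorabschätzung*, Invent. Math. 62 (1981), 367–380.
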